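\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Nil}{\mathrm{Nil}_3}
\newcommand{\one}{\mathbf{1}}
\newcommand{\di}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\spt}{\mathrm{spt}\,}
\newcommand{\dive}{\mathrm{div}\,}
\newcommand{\DD}{\mathcal{D}}

\begin{document}

\title{A parabolicity principle in the Heisenberg group\\ and the Bernstein problem for $\HH$-regular surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We solve the Bernstein problem in the first Heisenberg group in its intrinsic class of regularity: an entire perimeter minimizer bounded by an $\HH$-regular surface is a vertical half-space. With no regularity assumption, we show that every entire minimizer is monotone in the direction of the centre, and that its boundary is a union of horizontal half-lines. The results come from a parabolicity principle in which the critical growth of the mass is quartic instead of quadratic. The same principle classifies the area minimizing surfaces of the Riemannian Heisenberg space, and gives a barrier principle at infinity there.
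\end{abstract}

\tableofcontents

\section{Introduction}

Bernstein's theorem, in its variational form, says that a set minimizing perimeter in the whole of $\R^3$ is a half-space. Its counterpart in the first Heisenberg group has been studied for about twenty years. Let $\HH$ be $\R^3$ with the product
\[
(x,y,z)\cdot(x',y',z')=\Big(x+x',\,y+y',\,z+z'+\tfrac12(xy'-yx')\Big)
\]
and the left invariant frame
\[
X=\partial_x-\tfrac y2\,\partial_z,\qquad Y=\partial_y+\tfrac x2\,\partial_z,\qquad Z=[X,Y]=\partial_z .
\]
The (horizontal) perimeter $P(E;\cdot)$ of a measurable set $E$ is the total variation of the distribution $(X\one_E,Y\one_E)$. A set of locally finite perimeter is an \emph{entire minimizer} if $P(E;U)\le P(F;U)$ whenever $U$ is open and bounded and $E\triangle F\Subset U$. Sets are identified up to null sets, and the boundary of $E$ is $S=\spt P(E;\cdot)$. The vertical half-spaces $\{ax+by>c\}$ are entire minimizers, and the Bernstein problem asks under which regularity of $S$ there are no others. What is known can be summarized as follows.

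\begin{itemize}
\item[-] If $S$ has some \emph{Euclidean} regularity and no characteristic points, then it is a vertical plane, and stability is enough. This was proved
\begin{itemize}
\item[-] for entire intrinsic graphs of class $C^2$, by V. Barone Adesi, F. Serra Cassano and D. Vittone \cite{BSV};
\item[-] for complete $C^2$ surfaces, by D. Danielli, N. Garofalo, D.M. Nhieu and S. Pauls \cite{DGNP} and by A. Hurtado, M. Ritor\'e and C. Rosales \cite{HRR};
\item[-] for complete $C^1$ surfaces, by M. Galli and M. Ritor\'e \cite{GR};
\item[-] for intrinsic graphs of locally Lipschitz functions, by S. Nicolussi Golo and F. Serra Cassano \cite{NS}, with later extensions to other Lipschitz surfaces \cite{GiR} and to some Sobolev graphs \cite{NSV}.
\end{itemize}
\item[-] If $S$ is an entire intrinsic graph which is \emph{assumed to be ruled} by horizontal lines, and $E$ is a minimizer, then $S$ is a vertical plane, by a theorem of R. Young \cite{Young}.
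\item[-] If the horizontal normal is allowed to be \emph{discontinuous}, there are many other minimizers. The simplest is $\{z>0\}$. R. Monti, F. Serra Cassano and D. Vittone \cite{MSV} found one bounded by an entire intrinsic graph, and large families appear in \cite{Ritore,NR}.
\end{itemize}

These results leave open the case of the surfaces that play the role of $C^1$ surfaces in $\HH$, namely the $\HH$-regular surfaces of B. Franchi, R. Serapioni and F. Serra Cassano \cite{FSS}. We say that $E$ has \emph{$\HH$-regular boundary} if near each point of $S$ it has the form $\{F>0\}$, where $F$, $XF$, $YF$ are continuous and $(XF,YF)\neq0$. Such a boundary can be a Euclidean fractal \cite{KS}. The usual normal variations are then unavailable, and one does not know beforehand that a minimizer is ruled.

The aim of this paper is to settle this case, and at the same time to describe entire minimizers with no regularity at all. Our first step resembles the way in which E.S. Gama, J.H. Lira, L. Mari and A.A. Medeiros \cite{GLMM} obtain their barrier principle at infinity. They deform a varifold $V$ along an ambient vector field, cut off at a large scale $R$, and control the error by the mass $\|V\|(B_R)$ alone. No smoothness of $V$ is involved, and one gets a Liouville theorem under the parabolicity condition $\int^\infty R\,\di R/\|V\|(B_R)=\infty$. Minimizers in $\HH$ have cubic growth, so they miss this condition by a full power of $R$. We show that the field $Z$ can be cut off, among contact vector fields, at a cost of order $R^{-4}$ instead of $R^{-2}$. The parabolicity condition then becomes
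\begin{equation}\label{quartic}
\int^\infty\frac{R^3\,\di R}{\|V\|(B_R)}=\infty ,
\end{equation}
which every minimizer satisfies. Here and below $B_R=\{x^2+y^2<R^2,\ |z|<R^2\}$. Calibrations are recalled in Section \ref{sec_cal}.

\begin{theorem}\label{main}
Let $E\subset\HH$ be an entire minimizer with boundary $S\neq\varnothing$.
\begin{itemize}
\item[$(\mathbb A)$] There is a $1$-Lipschitz function $h:\R^2\to\R$ such that $E$ is calibrated by the field $(-h_y,h_x)$, which does not depend on $z$.
\item[$(\mathbb B)$] Either $E$ or its complement has the form $\{z>\phi(x,y)\}$, with $\phi:\R^2\to[-\infty,\infty]$. In particular, $E$ has locally finite Euclidean perimeter. Moreover, every point of $S$ is the origin of a horizontal half-line contained in $S$.
\item[$(\mathbb C)$] If $E$ has $\HH$-regular boundary, then $E$ is a vertical half-space.
\end{itemize}
\end{theorem}

\begin{remark}[\textbf{Sharpness}]
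Calibrated sets are minimizers, so $(\mathbb A)$ is a characterization. By the examples in \cite{MSV}, the continuity of the normal in $(\mathbb C)$ cannot be dropped, even for entire intrinsic graphs. Those examples, and the ones in \cite{Ritore,NR}, are graphs in the direction of $z$. Item $(\mathbb B)$ shows that this is forced.
\end{remark}

\begin{remark}[\textbf{On the hypotheses}]
Unlike the theorems for Euclidean regular surfaces, Theorem \ref{main} uses minimality and not just stability. This is also the setting of \cite{Young}, and \cite{NS} contains non-planar graphs of low regularity that are stable. We do not assume that $S$ is a graph, or that it is connected.
\end{remark}

The principle applies as well to the Riemannian space $\Nil$, which is $\HH$ with the metric making $X,Y,Z$ orthonormal. Here an entire graph is a surface $\{z=\phi(x,y)\}$ with $\phi$ smooth on $\R^2$. The minimal ones were classified by I. Fern\'andez and P. Mira \cite{FM}. B. Daniel, W.H. Meeks and H. Rosenberg \cite{DMR} conjectured that entire graphs and vertical planes are the only complete stable minimal surfaces in $\Nil$. This is known for parabolic surfaces, in particular for quadratic area growth, by work of J.M. Manzano, J. P\'erez and M.M. Rodr\'iguez \cite{MPR}.

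\begin{theorem}\label{riem}
Let $\Sigma\to\Nil$ be a connected, two-sided, properly immersed, stable minimal surface without boundary, whose area $\|\Sigma\|(B_R)$ satisfies \eqref{quartic}. Then $\Sigma$ is a vertical plane or an entire graph. In particular, these are the only connected surfaces that bound an entire minimizer of the Riemannian perimeter.
\end{theorem}

The volume of $B_R$ is itself of order $R^4$. Therefore, the level sets of a distance function supply the area bound needed in Theorem \ref{riem}, and we get a barrier principle at infinity.

\begin{corollary}\label{half}
Let $\Sigma_1,\Sigma_2\subset\Nil$ be disjoint, connected, properly embedded minimal surfaces without boundary. Suppose that either $\dist(\Sigma_1,\Sigma_2)>0$, or $\Sigma_1$ satisfies \eqref{quartic}. Then $\Sigma_1,\Sigma_2$ are two parallel vertical planes, or an entire graph and one of its vertical translates.
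\end{corollary}

\begin{remark}[\textbf{What is not proved}]
The conclusion of Corollary \ref{half}, for arbitrary disjoint proper minimal surfaces, is the strong half-space conjecture of \cite{DMR}. We prove neither that conjecture nor the one on stable surfaces in full generality. Our method is also confined to the first Heisenberg group: in $\HH^n$ the cost of the cut-off on a minimizer is of order $R^{2n-3}$.
\end{remark}

\subsection{The smooth case}

Let $\Sigma\subset\Nil$ be a stable minimal surface with unit normal $N$, and consider the Jacobi field $\nu=\langle Z,N\rangle$. To prove that $\nu$ has a sign, one usually tests the second variation with $\Phi\nu$, where $\Phi$ is a cut-off at scale $R$. This is the normal part of $\Phi Z$. The flow of $\Phi Z$ tilts horizontal planes by an angle of order $R^{-1}$, and the resulting error is $R^{-2}\|\Sigma\|(B_R)$. The flow of the corrected field
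\begin{equation}\label{contact}
W=\Phi Z+(Y\Phi)X-(X\Phi)Y
\end{equation}
preserves the horizontal distribution. What remains of the distortion involves $Z\Phi$ and second horizontal derivatives of $\Phi$, which are of order $R^{-2}$. The error drops to $R^{-4}\|\Sigma\|(B_R)$, and Theorem \ref{riem} follows.

For the horizontal perimeter there is no Jacobi operator and no strong maximum principle to finish the argument. However, the same estimate shows that the vertical translates of $E$ share a calibration. This yields the function $h$ in $(\mathbb A)$. We then decompose the boundary of a vertical average of $E$ into segments along which $h$ grows at unit speed, and read $(\mathbb B)$ and $(\mathbb C)$ off the geometry of these segments.

Several ingredients are borrowed. Comparing a minimizer with a cut-off translate of itself is an idea of O. Savin and E. Valdinoci \cite{SV}, and its linear version goes back to \cite{BCN,AC}. The fields \eqref{contact} are classical \cite{KR}, and contact variations of intrinsic graphs were studied in \cite{Golo}. The calibrations we use are those of the least gradient problem \cite{Anz,MRS}, and Lemma \ref{rays} is standard in optimal transport \cite{CFM}.

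\section{Preliminaries}

We write
\[
\pi(x,y,z)=(x,y),\qquad \tau_t(x,y,z)=(x,y,z+t),\qquad \delta_R(x,y,z)=(Rx,Ry,R^2z),
\]
so that $B_R=\delta_RB_1$. Set $\nabla f=(Xf,Yf)$. For functions of $(x,y)$ this is the usual gradient. We say that $f\in BV_\loc$ if $f\in L^1_\loc$ and the distribution $Df=(Xf,Yf)$ is a Radon measure. With $J(a,b)=(b,-a)$, define the unit vector $e_f$ by
\[
J\,Df=e_f\,|Df| ,
\]
and let $e_E=e_{\one_E}$. Thus $e_E$ is the horizontal tangent direction of $S$. A \emph{horizontal segment} of length $\ell$ and direction $a\in\mathbb S^1$ is a curve $s\mapsto p\cdot(sa,0)$, $s\in[0,\ell]$. From the group law,
\begin{equation}\label{stay}
p\in B_r\quad\Longrightarrow\quad p\cdot(sa,0)\in B_{r+|s|}.
\end{equation}

We need three standard facts.
\begin{itemize}
\item[(F1)] Let $f^\eps$ be the average of the left translates of $f\in BV_\loc$ against a smooth approximate identity. Then $f^\eps$ is smooth, $f^\eps\to f$ in $L^1_\loc$, and $|\nabla f^\eps|\,\di p\to|Df|$ weakly as measures.
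\item[(F2)] By the coarea formula \cite{FSS0}, an entire minimizer satisfies $P(E;U)\le|Df|(U)$ whenever $U$ is open and bounded, $f\in BV_\loc$, and $f-\one_E$ has compact support in $U$. The choice $f=(1-\chi)\one_E$, with $\chi$ a dilated cut-off, gives
\begin{equation}\label{cubic}
P(E;B_R)\le CR^3 .
\end{equation}
\item[(F3)] If $E$ has $\HH$-regular boundary, then $S$ is a topological surface and $e_E$ is continuous on $S$. This is the implicit function theorem of \cite{FSS}.
\end{itemize}

The next lemma is also from \cite{FSS}. We include its short proof.

\begin{lemma}\label{const}
If $f\in BV_\loc$ and $e_f$ is constant, then $Zf=0$, and $f$ is a monotone function of a linear form in $(x,y)$.
\end{lemma}

\begin{proof}
After a rotation about the $z$-axis, $Yf=0$ and $Xf\ge0$. Then $Y(Zf)=0$ and $Y(Xf)=-Zf$. Hence the flow of $Y$ at time $s$ pulls $Xf$ back to $Xf-sZf$. This distribution is non-negative for every $s\in\R$, so $Zf=0$. It follows that $\partial_yf=0$ and $\partial_xf\ge0$.
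\end{proof}

Let $h:\R^2\to\R$ be $1$-Lipschitz. An \emph{$h$-segment} is an oriented segment $[q,q']$, $q\ne q'$, with $h(q')-h(q)=|q'-q|$. For $\delta>0$, let $A_\delta$ be the closed set of points $q$ such that $[q-\delta e,q+\delta e]$ is an $h$-segment for some unit vector $e=e(q)$.

\begin{lemma}\label{rays}
The following hold.
\begin{itemize}
\item[(i)] At each $q\in A_\delta$, $h$ is differentiable and $\nabla h(q)=e(q)$. The map $e$ is Lipschitz on $A_\delta$.
\item[(ii)] For a.e. $q\in\R^2$, every $h$-segment with an endpoint at $q$ can be prolonged beyond $q$ as an $h$-segment.
\item[(iii)] Let $a,b$ be unit vectors. Suppose that $h(q_++sa)=h(q_+)+s$ and $h(q_--sb)=h(q_-)-s$ for all $s\ge0$. Then $a=b$ and $h(q)-a\cdot q$ is bounded. If $q_+=q_-$, it is constant.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The function $h$ lies between $h(q+\delta e)-|\cdot-(q+\delta e)|$ and $h(q-\delta e)+|\cdot-(q-\delta e)|$. Both are smooth near $q$, with value $h(q)$ and gradient $e$ at $q$. If $q,q'\in A_\delta$ have directions $e,e'$, then
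\begin{align*}
4\delta&=\big[h(q+\delta e)-h(q'-\delta e')\big]+\big[h(q'+\delta e')-h(q-\delta e)\big]\\
&\le|\delta(e+e')+(q-q')|+|\delta(e+e')-(q-q')|\le2\sqrt{\delta^2|e+e'|^2+|q-q'|^2}.
\end{align*}
Thus $\delta|e-e'|\le|q-q'|$.

(ii) We treat final points, the other case being symmetric. For $s\in[\delta,2\delta]$, let $G^s$ be the set of $q'\in A_\delta$ whose maximal $h$-segment ends at $q'+se(q')$. These Borel sets are pairwise disjoint, so one of them is null. Its image under the Lipschitz map $q'\mapsto q'+se(q')$ is null as well. This image contains the final point of every $h$-segment of length at least $3\delta$ that cannot be prolonged forward. Take the union over $\delta=1/k$.

(iii) Let $s\to\infty$ in $h(q_++sa)-|q-q_+-sa|\le h(q)\le h(q_--sb)+|q-q_-+sb|$ to get
\[
h(q_+)+a\cdot(q-q_+)\le h(q)\le h(q_-)+b\cdot(q-q_-)\qquad\forall\,q\in\R^2 .
\]
All the claims follow.
\end{proof}

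\section{Parabolicity in the vertical direction}

Fix $\Phi\in C^\infty_c(B_3)$ with $\Phi=1$ on $B_2$. Let $W$ be as in \eqref{contact}, and let $\Theta_s$ be its flow. The horizontal distribution is the kernel of $\alpha=\di z+\frac12(y\,\di x-x\,\di y)$, and $\di\alpha=-\di x\wedge\di y$. By Cartan's formula,
\[
\mathcal L_W\alpha=\di\Phi-(X\Phi)\,\di x-(Y\Phi)\,\di y=(Z\Phi)\,\alpha .
\]
Hence $\Theta_s$ preserves the horizontal distribution. For $R\ge1$ define
\[
\Theta^R_t=\delta_R\circ\Theta_{t/R^2}\circ\delta_R^{-1}.
\]
This is the flow of a field $W_R$ which has compact support in $B_{3R}$ and equals $Z$ on $B_{2R}$. In particular,
\begin{equation}\label{transl}
\Theta^R_t=\tau_t\quad\text{on }B_R,\qquad\text{for }|t|\le R^2 .
\end{equation}

\begin{proposition}\label{second}
There is an absolute constant $C$ such that, for $R\ge1$ and $|t|\le R^2$, every set $E$ of locally finite perimeter and every $2$-varifold $V$ in $\Nil$ satisfy
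\begin{align}
\Big|\frac{\di^2}{\di t^2}P(\Theta^R_tE;B_{3R})\Big|&\le\frac{C}{R^4}\,P(E;B_{3R}),\label{second_P}\\
\Big|\frac{\di^2}{\di t^2}\big\|(\Theta^R_t)_\sharp V\big\|(B_{3R})\Big|&\le\frac{C}{R^4}\,\|V\|(B_{3R}).\label{second_V}
\end{align}
\end{proposition}

\begin{proof}
In the frame $X,Y,Z$, the differential of $\delta_R$ is $\mathrm{diag}(R,R,R^2)$. Since $\Theta_s$ preserves horizontal vectors,
\[
\di\Theta_s=\begin{pmatrix}M_s&b_s\\0&\lambda_s\end{pmatrix},\qquad
\di\Theta^R_t(p)=\begin{pmatrix}M_s&R^{-1}b_s\\0&\lambda_s\end{pmatrix}\big(\delta_R^{-1}p\big),\qquad s=\frac t{R^2},
\]
where $M_s$ is a $2\times2$ block. The zero block is the essential point, as it would otherwise be multiplied by $R$. For $|s|\le1$, the second matrix, its inverse and its first two derivatives in $s$ are bounded uniformly in $p$ and $R\ge1$. The same is then true of the first two $s$-derivatives of its Jacobian on any $2$-plane. Integrating against $V$ and using $\partial_t=R^{-2}\partial_s$ gives \eqref{second_V}.

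Next, write $D\one_E=\nu_E\,P(E;\cdot)$. By the chain rule and a change of variables,
\[
P(\Theta^R_tE;B_{3R})=\int_{B_{3R}}|\lambda_s\det M_s|\,\big|M_s^{-T}\nu_E\big|\,\di P(E;\cdot),
\]
with $\lambda_s$ and $M_s$ evaluated at $\delta_R^{-1}p$. The integrand is smooth in $s$, with uniformly bounded second derivative. This proves \eqref{second_P}.
\end{proof}

\begin{theorem}[\textbf{Parabolicity}]\label{para}
The following hold.
\begin{itemize}
\item[a.] If $E$ is an entire minimizer, then for $R\ge1$ and $|t|\le R^2$
\begin{equation}\label{almost}
0\le P(\Theta^R_tE;B_{3R})-P(E;B_{3R})\le\frac{Ct^2}{R}.
\end{equation}
\item[b.] Let $\Sigma\to\Nil$ be a two-sided, properly immersed minimal surface satisfying \eqref{quartic}, with index form $Q$, and let $\nu=\langle Z,N\rangle$. For all $r,\eps>0$ there is $\psi\in C^\infty_c(\Sigma)$ such that $\psi=\nu$ in $B_r$ and $Q(\psi,\psi)<\eps$.
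\end{itemize}
\end{theorem}

\begin{proof}
a. The function $t\mapsto P(\Theta^R_tE;B_{3R})$ is smooth and has a minimum at $t=0$. By \eqref{second_P} and \eqref{cubic}, its second derivative is at most $C/R$.

b. Let $\psi_k=\langle W_{2^k},N\rangle$. Since $\Sigma$ is minimal, $Q(\psi_k,\psi_k)$ is the second variation of the area along $W_{2^k}$. By \eqref{second_V},
\[
Q(\psi_k,\psi_k)\le q_k:=C\,2^{-4k}\,\|\Sigma\|(B_{3\cdot2^k}),
\]
and \eqref{quartic} gives $\sum 1/q_k=\infty$, the sum being taken over large $k$. If $l>k$, then $\psi_l$ coincides with the Jacobi field $\nu$ near the support of $\psi_k$, so $Q(\psi_k,\psi_l)=0$. Choose a large $k_0$ with $2^{k_0}>r$, and set
\[
\psi=\frac1{m}\sum_{k=k_0}^{k_1}\frac{\psi_k}{q_k},\qquad m=\sum_{k=k_0}^{k_1}\frac1{q_k}.
\]
Then $\psi=\nu$ in $B_r$ and $Q(\psi,\psi)\le1/m$, which is less than $\eps$ for $k_1$ large.
\end{proof}

\section{Construction of the calibration}\label{sec_cal}

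Let $U\subset\HH$ be open. We call $\sigma\in L^\infty(U;\R^2)$ \emph{admissible} if $|\sigma|\le1$ and $\int\sigma\cdot\nabla\psi\,\di p=0$ for all $\psi\in C_c^\infty(U)$. For $f\in BV_\loc$, consider the distribution
\begin{equation}\label{defect}
\DD[\sigma,f](\psi)=\int\psi\,\di|Df|+\int f\,\sigma\cdot\nabla\psi\,\di p,\qquad\psi\in C^\infty_c(U).
\end{equation}
If $f$ is smooth, it has density $|\nabla f|-\sigma\cdot\nabla f$. By (F1), in general $\DD[\sigma,f]$ is a measure and $0\le\DD[\sigma,f]\le2|Df|$.

\begin{definition}
An admissible field $\sigma$ \emph{calibrates} $f$ in $U$ if $\DD[\sigma,f]=0$. It calibrates $E$ if it calibrates $\one_E$.
\end{definition}

For fixed $f$ and $\psi$, the expression \eqref{defect} is affine and weakly-$*$ continuous in $\sigma$. Also, let $U$ be bounded and let $f'-f$ have compact support in $U$. Taking $\psi=1$ near this support and letting $\psi\uparrow1$, we find
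\begin{equation}\label{mass}
\DD[\sigma,f'](U)-\DD[\sigma,f](U)=|Df'|(U)-|Df|(U).
\end{equation}
Thus calibrated sets are minimizers. The converse follows from convex duality.

\begin{lemma}\label{dual}
Let $E$ be an entire minimizer, and let $U=B_r$ with $P(E;\partial U)=0$. Then $E$ is calibrated in $U$ by some admissible field.
\end{lemma}

\begin{proof}
Let $f=\one_E$, let $f^\eps$ be as in (F1), and put
\[
d_\eps=\inf\Big\{\int_U|\nabla(f^\eps+\varphi)|\,\di p\ :\ \varphi\in C^\infty_c(U)\Big\}.
\]
Let $U'=B_{r'}$ with $r'>r$, and take $\chi\in C^\infty_c(U')$ with $0\le\chi\le1$ and $\chi=1$ near $\overline U$. Applying (F2) in $U'$ to $f+\chi(f^\eps-f)+\varphi$ and taking the infimum over $\varphi$, we get
\[
P(E;U)\le d_\eps+\int_{U'\setminus U}|\nabla f^\eps|\,\di p+\int|\nabla\chi|\,|f^\eps-f|\,\di p .
\]
Let $\eps\to0$ and then $r'\downarrow r$. This gives
\[
\liminf_{\eps\to0}d_\eps\ge P(E;U)=\lim_{\eps\to0}\int_U|\nabla f^\eps|\,\di p .
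\]
The number $d_\eps$ is the distance in $L^1(U;\R^2)$ from $\nabla f^\eps$ to the subspace $\{\nabla\varphi\}$. By the Hahn-Banach theorem, there is an admissible $\sigma^\eps$ with $\int_U\sigma^\eps\cdot\nabla f^\eps\,\di p=d_\eps$. Hence $\DD[\sigma^\eps,f^\eps](U)\to0$. Passing to the limit in \eqref{defect}, we see that any weak-$*$ limit of the fields $\sigma^\eps$ calibrates $f$.
\end{proof}

\begin{proposition}\label{inv}
An entire minimizer $E$ is calibrated in $\HH$ by $(-h_y,h_x)$, for some $1$-Lipschitz function $h:\R^2\to\R$.
\end{proposition}

\begin{proof}
For $R\ge1$, Lemma \ref{dual} gives a field $\sigma^R$ that calibrates $E$ in some $B_r$ with $r>3R$. Let $|t|\le R^2$. By \eqref{transl}, the sets $\Theta^R_tE$ and $\tau_tE$ agree in $B_R$. So \eqref{mass} and \eqref{almost} yield
\[
\DD[\sigma^R,\one_{\tau_tE}](B_R)\le\DD[\sigma^R,\one_{\Theta^R_tE}](B_r)\le\frac{Ct^2}{R}.
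\]
A weak-$*$ limit $\sigma'$ of $\sigma^R$, along a sequence $R\to\infty$, is admissible in $\HH$ and calibrates $\tau_tE$ for every $t$. Equivalently, each $\sigma'\circ\tau_t$ calibrates $E$. So do the averages $\frac1{2T}\int_{-T}^T\sigma'\circ\tau_t\,\di t$, and so does a weak-$*$ limit $\sigma$ of these averages as $T\to\infty$. The field $\sigma$ is independent of $z$. It is therefore a divergence free field in $\R^2$ with $|\sigma|\le1$, and has the stated form.
\end{proof}

Let $h_\eps$ be the standard mollification of $h$ in $\R^2$. The smooth admissible fields $\sigma_\eps=(-\partial_yh_\eps,\partial_xh_\eps)$ converge weakly-$*$ to $\sigma=(-h_y,h_x)$, and $J\sigma_\eps=\nabla h_\eps$. Integrating by parts,
\[
\DD[\sigma_\eps,f]=(1-\nabla h_\eps\cdot e_f)\,|Df| .
\]
Consequently, if $\sigma$ calibrates $f$, then
\begin{equation}\label{key}
\lim_{\eps\to0}\int_K(1-\nabla h_\eps\cdot e_f)\,\di|Df|=0\qquad\text{for every compact set }K .
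\end{equation}

\section{Decomposition into segments}

Throughout this section, $E$ is an entire minimizer and $h$ is given by Proposition \ref{inv}. Fix $0\le\rho\in C^\infty_c(\R)$ with $\int\rho=1$, and define
\begin{equation}\label{average}
f=\int\rho(t)\,\one_{\tau_tE}\,\di t,\qquad g=Zf=\int\rho'(t)\,\one_{\tau_tE}\,\di t .
\end{equation}
The functions $g$ and $Zg$ are bounded, and $Xg,Yg$ are measures. Hence $g$ has locally bounded variation in the Euclidean sense too. Since $\sigma$ calibrates every $\tau_tE$, integrating \eqref{defect} in $t$ gives
\[
\DD[\sigma,f]=|Df|-\int\rho(t)\,P(\tau_tE;\cdot)\,\di t\le0 .
\]
The left-hand side is non-negative. Therefore $\sigma$ calibrates $f$, and
\begin{equation}\label{nocancel}
|Df|=\int\rho(t)\,P(\tau_tE;\cdot)\,\di t .
\end{equation}

We regard $\mu=(Yf)X-(Xf)Y$ as an $\R^3$-valued measure. Its first two components are $e_f|Df|$. As $X$ and $Y$ are divergence free, its Euclidean divergence is
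\[
\dive\mu=XYf-YXf=g .
\]
We shall use the following theorem of S.K. Smirnov \cite[Thm. C]{Smirnov}. For an oriented Lipschitz curve $\gamma$ from $\gamma_-$ to $\gamma_+$, let $[\gamma]$ be the vector measure given by integration along $\gamma$.

\begin{quote}
\emph{Let $T$ be a finite $\R^3$-valued measure on $\R^3$ whose divergence is a finite measure. Then there are a divergence free measure $T_0$ and a finite measure $\eta$ on simple oriented curves of finite length such that
\[
T=T_0+\int[\gamma]\,\di\eta,\qquad|T|=|T_0|+\int\big|[\gamma]\big|\,\di\eta ,
\]
and the images of $\eta$ under $\gamma\mapsto\gamma_-$ and $\gamma\mapsto\gamma_+$ are $(\dive T)^+$ and $(\dive T)^-$.}
\end{quote}

\begin{proposition}\label{dec}
For every $R>0$ there is a measure $\eta$ on horizontal segments with the following properties.
\begin{itemize}
\item[a)] Almost every $\gamma$ lies in $\spt|Df|$ and projects onto an $h$-segment.
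\item[b)] In $B_R$, the measure $|Df|$ is the integral with respect to $\eta$ of the length measures of the segments. For almost every $\gamma$, the vector $e_f$ is the direction of $\gamma$ at almost every point of $\gamma\cap B_R$.
\item[c)] In $B_R$, the points $\gamma_-$ and $\gamma_+$ are distributed as $g^+\di p$ and $g^-\di p$, respectively.
\item[d)] Almost every $\gamma$ has at most one endpoint in $B_R$.
\end{itemize}
\end{proposition}

\begin{proof}
Apply Smirnov's theorem to $T=\chi\mu$, where $0\le\chi\in C^\infty_c(\HH)$ and $\chi=1$ on $B_R$. Since $\dive T=g$ in $B_R$, c) holds. The total variations add up, so $T_0$ and almost every $[\gamma]$ are concentrated on $\spt T$ and have the same polar vector as $T$. In particular they are horizontal, and b) holds once we know that $T_0=0$.

For a vector measure $T'=(T'_1,T'_2,T'_3)$, put
\[
\Lambda_\eps(T')=\big|(T'_1,T'_2)\big|(\R^3)-\int\nabla h_\eps\cdot\di(T'_1,T'_2)\ \ge0 .
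\]
Because the polar vectors agree, $\Lambda_\eps(T)=\Lambda_\eps(T_0)+\int\Lambda_\eps([\gamma])\,\di\eta$. By \eqref{key}, $\Lambda_\eps(T)\to0$. The measure $T_0$ is divergence free with compact support, so the integral in $\Lambda_\eps(T_0)$ vanishes. Thus the first two components of $T_0$ are zero, and $T_0=0$ because it is horizontal. Moreover,
\[
\Lambda_\eps([\gamma])=\mathrm{length}(\pi\gamma)-h_\eps(\pi\gamma_+)+h_\eps(\pi\gamma_-).
\]
By Fatou's lemma, $h(\pi\gamma_+)-h(\pi\gamma_-)=\mathrm{length}(\pi\gamma)$ for almost every $\gamma$. Then $\pi\gamma$ is an $h$-segment and $\gamma$ is a horizontal segment. This proves a) and b).

To prove d), we show that $g$ is constant along the lifts of $h$-segments. Fix rational numbers $\delta,\ell>0$. By Lemma \ref{rays}(i), the map $e$ extends from $A_\delta$ to a bounded Lipschitz map $(\hat e_1,\hat e_2)$ on $\R^2$. The field $\hat W=\hat e_1X+\hat e_2Y$ is locally Lipschitz, and its flow $\Psi_s$ is locally bi-Lipschitz.

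At every point of $A_\delta$ the function $h$ is differentiable, so $\nabla h_\eps\to e$ there. Applying \eqref{key} to $\one_E$, we deduce that $e_E=e\circ\pi$ at $P(E;\cdot)$-almost every point of $\pi^{-1}(A_\delta)$. Since $e_E$ is orthogonal to $\nu_E$, the measure $\hat W\one_E$ vanishes on $\pi^{-1}(A_\delta)$. This set and the field $\hat W$ are invariant under $\tau_t$, so by \eqref{average}
\begin{equation}\label{vanish}
|\hat Wg|\big(\pi^{-1}(A_\delta)\big)=0 .
\end{equation}

Let $K$ be the compact set of points $p\in\overline B_R$ such that $q=\pi p\in A_\delta$ and $[q-\delta e(q),\,q+(\ell+\delta)e(q)]$ is an $h$-segment. For $p\in K$ and $s\in[0,\ell]$ we have $\Psi_s(p)=p\cdot(se(q),0)$. The union $K'$ of these trajectories is compact and contained in $\pi^{-1}(A_\delta)$. Let $g_\eps=\varrho_\eps*g$ be a Euclidean mollification, and let $D^{\rm e}g$ be the Euclidean derivative of $g$. As $\hat W$ is locally Lipschitz,
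\[
|\hat Wg_\eps|\le\varrho_\eps*|\hat Wg|+C\eps\,\varrho_\eps*|D^{\rm e}g|\qquad\text{on }K'.
\]
Together with \eqref{vanish} and the compactness of $K'$, this gives
\[
\int_K\sup_{0\le s\le\ell}\big|g_\eps(\Psi_sp)-g_\eps(p)\big|\,\di p\le C\int_{K'}|\hat Wg_\eps|\,\di p\longrightarrow0 .
\]
Pass to a subsequence along which the integrand on the left tends to zero almost everywhere. We conclude that, for almost every $p\in K$,
\begin{equation}\label{along}
g(\Psi_sp)=g(p)\qquad\text{for each $s\in[0,\ell]$ such that $\Psi_sp$ is a Lebesgue point of $g$},
\end{equation}
where $g$ is represented by its Lebesgue values.

Consider now the segments with both endpoints in $B_R$. By c), both endpoints have absolutely continuous distributions. So, for almost every such $\gamma$:
\begin{itemize}
\item[-] $\gamma_-$ and $\gamma_+$ are Lebesgue points of $g$, with $g(\gamma_-)>0>g(\gamma_+)$;
\item[-] $\pi\gamma$ can be prolonged at both ends, by Lemma \ref{rays}(ii), so that $\gamma_-\in K$ and $\gamma_+=\Psi_s(\gamma_-)$ for some rational $\delta,\ell$ and some $s\le\ell$;
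\item[-] $\gamma_-$ lies in none of the countably many null sets excluded in \eqref{along}.
\end{itemize}
The last two items give $g(\gamma_-)=g(\gamma_+)$, contradicting the first. Hence these segments form an $\eta$-null set.
\end{proof}

\section{Proof of Theorem \ref{main}}

Item $(\mathbb A)$ is Proposition \ref{inv}.

\begin{proof}[Proof of $(\mathbb B)$]
We first claim that the function $g$ in \eqref{average} does not change sign. Suppose that it does, and fix $r_0$ such that neither $g^+$ nor $g^-$ vanishes almost everywhere in $B_{r_0}$. By \eqref{stay} and Proposition \ref{dec}d), if $r<R$, then almost every segment that meets $B_r$ has length at least $R-r$. By a) and c), there are then arbitrarily long $h$-segments starting in the disc $\pi(B_{r_0})$, and arbitrarily long ones ending there. In the limit we obtain two half-lines as in Lemma \ref{rays}(iii). Hence there are a unit vector $a$ and a constant $C_0$ such that
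\[
|h(q)-a\cdot q|\le C_0\qquad\forall\,q\in\R^2 .
\]
An $h$-segment of length $\ell$ and direction $a'$ thus satisfies $\ell\,(1-a\cdot a')\le2C_0$. By Proposition \ref{dec}b),
\[
1-a\cdot e_f\le\frac{2C_0}{R-r}\qquad\text{$|Df|$-a.e. in }B_r .
\]
Letting $R\to\infty$ and then $r\to\infty$, we get $e_f=a$. Lemma \ref{const} gives $g=0$, a contradiction.

Now choose kernels $\rho_k$ supported in $(-1/k,1/k)$, and let $f_k$ be the corresponding averages. They converge to $\one_E$ in $L^1_\loc$, and $Zf_k$ has the same sign for infinitely many $k$. Replacing $E$ by its complement and $h$ by $-h$ if necessary, we may assume that $Z\one_E\ge0$. Then $E=\{z>\phi(x,y)\}$ for some $\phi:\R^2\to[-\infty,\infty]$. Since $X\one_E$, $Y\one_E$ and $Z\one_E$ are all measures, $E$ has locally finite Euclidean perimeter.

It remains to find the half-lines. Fix $p\in S$ and $R$ with $p\in B_R$. We have $Zf_k\ge0$, so by Proposition \ref{dec}c) almost no segment of the decomposition of $f_k$ ends in $B_R$. By \eqref{nocancel},
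\[
\spt|Df_k|\subset\bigcup_{|t|\le1/k}\tau_tS ,
\]
and this support contains points tending to $p$ as $k\to\infty$. Using a) and b), we can therefore select a segment $\gamma_k$ of the $k$-th decomposition, enjoying those two properties, that passes through a point $p_k\to p$ and then continues until it leaves $B_R$. A subsequence of the arcs from $p_k$ to $\partial B_R$ converges to a horizontal segment in $S$, which goes from $p$ to $\partial B_R$ and projects onto an $h$-segment. Letting $R\to\infty$, we find a unit vector $a$ such that
\begin{equation}\label{halfline}
p\cdot(sa,0)\in S,\qquad h(\pi p+sa)=h(\pi p)+s\qquad\forall\,s\ge0 . \qedhere
\end{equation}
\end{proof}

\begin{proof}[Proof of $(\mathbb C)$]
We keep the normalization $Z\one_E\ge0$. By (F3), $e_E$ is continuous on the closed set $S$. Extend it to a continuous map $\tilde e:\HH\to\R^2$. The measure $e_{f_k}|Df_k|$ is the average of the vertical translates of $e_E\,P(E;\cdot)$, and by \eqref{nocancel} the measure $|Df_k|$ is the same average of the translates of $P(E;\cdot)$. Hence, for fixed $R$,
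\[
|e_{f_k}-\tilde e|\le\omega_k\quad\text{$|Df_k|$-a.e. in }B_R,\qquad\text{with }\ \omega_k\to0 .
\]
By Proposition \ref{dec}b), the segments $\gamma_k$ above can be chosen so that their direction is within $\omega_k$ of $\tilde e$ along $\gamma_k\cap B_R$. In the limit, $e_E=a$ at every point of the half-line \eqref{halfline}. In other words, the maps
\[
F_s(p)=p\cdot\big(s\,e_E(p),0\big),\qquad s\ge0,
\]
send $S$ into $S$ and satisfy
\begin{equation}\label{flow}
e_E(F_sp)=e_E(p),\qquad h(\pi F_sp)=h(\pi p)+s .
\end{equation}

Each $F_s$ is continuous, and it is proper by \eqref{stay}. It is injective, because \eqref{flow} gives $p=F_s(p)\cdot(-s\,e_E(F_sp),0)$. As $S$ is a topological surface, $F_s$ is open by invariance of domain. It is closed, being proper. Finally, it maps each component of $S$ into itself, since $p$ is joined to $F_s(p)$ by a segment in $S$. Therefore $F_s$ is onto.

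Fix $p\in S$ and let $a=e_E(p)$. Writing $p=F_s(p_s)$ and using \eqref{flow}, we obtain $h(\pi p-sa)=h(\pi p)-s$ for every $s\ge0$. Together with \eqref{halfline} and Lemma \ref{rays}(iii), this shows that $h$ is affine, with gradient $a$. Then $e_E=a$ by \eqref{key}, and $E$ is a vertical half-space by Lemma \ref{const}.
\end{proof}

\section{Proof of Theorem \ref{riem} and Corollary \ref{half}}

In this section areas, perimeters and distances refer to the metric of $\Nil$. The volume of $B_R$ is $2\pi R^4$, and the area of $\partial B_R$ is at most $CR^3$ for $R\ge1$. We use three known results on minimal surfaces in $\Nil$.
\begin{itemize}
\item[(N1)] A complete connected minimal surface that is everywhere transversal to $Z$ is an entire graph \cite{DH}.
\item[(N2)] A connected, properly immersed minimal surface lying on one side of a vertical plane is a parallel vertical plane \cite{DH}.
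\item[(N3)] A connected, properly immersed minimal surface lying on one side of an entire minimal graph is a vertical translate of that graph \cite{DMR}.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{riem}]
By stability, $\Sigma$ carries a positive Jacobi field $u$ \cite{FCS}, and
\[
Q(\psi,\psi)=\int_\Sigma u^2\,\big|\nabla^\Sigma(\psi/u)\big|^2\qquad\forall\,\psi\in C^\infty_c(\Sigma).
\]
Inserting the functions given by Theorem \ref{para}b, we see that $\nu/u$ is constant. If the constant is not zero, (N1) applies. If it is zero, $\Sigma$ is invariant under vertical translations. It is then the preimage under $\pi$ of a plane curve, which must be a line because $\Sigma$ is minimal.

Suppose now that $\Sigma$ bounds an entire minimizer $E$ of the Riemannian perimeter. Then $\Sigma$ is smooth, properly embedded, two-sided and stable. Comparison of $E$ with $E\setminus B_R$ gives $\|\Sigma\|(B_R)\le CR^3$, so \eqref{quartic} holds.
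\end{proof}

\begin{proof}[Proof of Corollary \ref{half}]
Let $E_i$ be the closed region bounded by $\Sigma_i$ that does not contain the other surface. Then $E_1\cap E_2=\varnothing$. Call a set $F$ \emph{separating} if $E_1\subset F\subset\HH\setminus E_2$. Minimize the perimeter among the separating sets that agree with $E_1$ outside $B_R$, and let $R\to\infty$. Comparison with $E_1$ gives local perimeter bounds. So a subsequence converges to a separating set $E$ that minimizes perimeter among its compactly supported separating variations.

Every point has a neighbourhood that meets at most one $E_i$, and in which that $E_i$ minimizes perimeter. In such a neighbourhood, replacing a competitor $F$ for $E$ by $F\cup E_1$, or by $F\setminus E_2$, does not increase its perimeter. Thus $E$ is an unconstrained minimizer near each point, and $\partial E$ is a smooth, properly embedded minimal surface. It is non-empty, because both $E_i$ have interior points.

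Let $\Sigma$ be a component of $\partial E$. By the maximum principle, $\Sigma$ either misses $\Sigma_1\cup\Sigma_2$ or coincides with one of the two. In both cases, the normal variations towards at least one side of $\Sigma$ are separating. Hence $Q(\psi,\psi)\ge0$ for $\psi\ge0$, and $\Sigma$ is stable.

For any separating set $F$, replacing $E$ by $F$ inside $B_R$ yields
\[
\|\Sigma\|(B_R)\le\mathrm{Area}(\partial F\cap B_{2R})+CR^3 .
\]
If $\Sigma_1$ satisfies \eqref{quartic}, take $F=E_1$. The last term does not affect \eqref{quartic}. Indeed, with $w_k=2^{-4k}\|\Sigma_1\|(B_{2^{k}})$ we have $\sum1/w_k=\infty$. Then $\sum1/(w_k+2^{-k})=\infty$ too, since either $w_k\ge2^{-k}$ for all large $k$, or the terms of this series are unbounded.

If instead $\dist(\Sigma_1,\Sigma_2)=d>0$, the sets $F_s=\{\dist(\cdot,E_1)\le s\}$ are separating for $0<s<d$. By the coarea formula, one of them has perimeter at most $CR^4/d$ in $B_{2R}$. So $\|\Sigma\|(B_R)=O(R^4)$.

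In either case Theorem \ref{riem} shows that $\Sigma$ is a vertical plane or an entire graph. Each $\Sigma_i$ coincides with $\Sigma$ or lies on one side of it, and the conclusion follows from (N2) and (N3).
\end{proof}

\end{document}
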